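\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,a4wide}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{defn}{Definition}[section]
\newtheorem{lem}[defn]{Lemma}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{rem}[defn]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\let\ptd=\partial
\let\lan=\langle
\let\ran=\rangle
\def\bE{\mathbb{E}}
\def\bP{\mathbb{P}}
\def\bR{\mathbb{R}}
\def\bT{\mathbb{T}}
\def\bZ{\mathbb{Z}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cH{\mathcal{H}}
\def\cI{\mathcal{I}}
\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\cP{\mathcal{P}}
\def\cW{\mathcal{W}}
\def\bu{\mathbf{u}}
\def\bv{\mathbf{v}}
\def\bw{\mathbf{w}}
\def\by{\mathbf{y}}
\def\bze{\boldsymbol{\zeta}}
\def\tP{\widetilde P}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

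\begin{document}
\title[Probabilistic well-posedness at every positive regularity]{Probabilistic well-posedness at every positive regularity for wave equations on $\bT^3$ with $3<p\le 4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the equation
\[
(\ptd_t^2-\Delta)u+|u|^{p-1}u=0,\qquad 3<p\le5,
\]
on $\bT^3$, with independent random Fourier coefficients of size $\lan n\ran^{-s-3/2}$ for $u(0)$ and $\lan n\ran^{-s-1/2}$ for $\ptd_tu(0)$. We prove almost sure global well-posedness, with polynomial bounds in time, for $s>\max(0,\frac{p-4}{p-1})$. When $3<p\le4$ this is the whole range in which such Gaussian data are functions. For the quintic equation it gives $s>\frac14$. Earlier global results stop at $s=\frac{p-3}{p-1}$. The main tool is a bound for the metric entropy of the set of approximate solutions of given energy.
\end{abstract}
\maketitle

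\section{Introduction}

This paper concerns real-valued solutions of
\begin{equation}\label{eq:wave}
\left\{
\begin{aligned}
&(\ptd_t^2-\Delta)u+|u|^{p-1}u=0,\qquad 3<p\le5,\\
&(u,\ptd_tu)|_{t=0}=(u_0,u_1),
\end{aligned}
\right.
\end{equation}
on $\bT^3=(\bR/2\pi\bZ)^3$. Write $\cH^s=H^s\times H^{s-1}$. The scaling exponent is $s_{cr}=\frac32-\frac2{p-1}$, and \eqref{eq:wave} is ill-posed in $\cH^s$ for $0<s<s_{cr}$, see \cite{CCT,BT1}.

Random data behave better. After Bourgain's work on invariant measures \cite{Bo94,Bo96}, Burq and Tzvetkov \cite{BT1,BT2} built a Cauchy theory for wave equations with supercritical random data. In \cite{BT3} they solved the cubic equation on $\bT^3$ globally for all $s\ge0$, by an energy estimate which needs no invariant measure. For higher powers this estimate requires more regularity. Oh and Pocovnicu \cite{OP1,OP2} treated $p=5$ for $s>\frac12$ through an integration by parts in time. For $3<p<5$, L\"uhrmann and Mendelson \cite{LM1,LM2} reached $s>\frac{p-1}{p+1}$ on $\bR^3$, Sun and Xia \cite{SX} reached $s>\frac{p-3}{p-1}$ on $\bT^3$, and Latocca \cite{La} added the endpoint $s=\frac{p-3}{p-1}$. Local solutions, however, exist almost surely for every $s>0$, since the random free wave is then bounded. The question left open is whether they are global. We answer it for $3<p\le4$ and a class of data containing the usual Gaussian measures.

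We give $\bT^3$ total mass one and let $(e_n)_{n\in\bZ^3}$ be the real orthonormal basis with $e_0=1$ and $\{e_n,e_{-n}\}=\{\sqrt2\cos(n\cdot x),\sqrt2\sin(n\cdot x)\}$. Let $g_{n,j}$ be independent real random variables such that, for some $c>0$,
\begin{equation}\label{eq:subg}
\bE\, e^{\gamma g_{n,j}}\le e^{c\gamma^2}\qquad(\gamma\in\bR,\ n\in\bZ^3,\ j=0,1).
\end{equation}
As in \cite{BT3}, the randomization of $\bu=(u_0,u_1)$, where $u_j=\sum_nc_{n,j}e_n$, is the pair $\bu^\omega$ given by
\begin{equation}\label{eq:rand}
u_j^\omega=\sum_ng_{n,j}(\omega)c_{n,j}e_n,\qquad j=0,1.
\end{equation}
We denote by $\cF^s$ the space of pairs with
\[
\sup_{n,j}\ \lan n\ran^{s+\frac32-j}|c_{n,j}|<\infty .
\]
It is contained in $\cH^\sigma$ exactly when $\sigma<s$. Let $S(t)\bu=\cos(t|\nabla|)u_0+|\nabla|^{-1}\sin(t|\nabla|)u_1$, and set
\[
X(I)=L^{\frac{2p}{p-3}}(I;L^{2p}(\bT^3)),\qquad \nu=\max\Big(0,\frac{p-4}{p-1}\Big).
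\]

\begin{thm}[Almost sure global well-posedness]\label{thm:main}
Let $3<p\le5$, $\nu<s<1$ and $\frac{p-3}{p-1}<s'<1$. Let $\bu\in\cF^s+\cH^{s'}$, and define $\bu^\omega$ by \eqref{eq:subg} and \eqref{eq:rand}. Almost surely, \eqref{eq:wave} has a global solution $u$ with data $\bu^\omega$ such that
\[
(u,\ptd_tu)\in\big(S(t)\bu^\omega,\ptd_tS(t)\bu^\omega\big)+C(\bR;\cH^1),
\]
and $u$ is the unique solution in $X([-T,T])$ for every $T$. Moreover, for each $\sigma<\min(s,s')$:
\begin{enumerate}[(i)]
\item the solutions with the truncated data $P_{\le N}\bu^\omega$ converge to $(u,\ptd_tu)$ in $C([-T,T];\cH^\sigma)$ for every $T$, as the dyadic number $N$ tends to infinity;
\item $\|(u,\ptd_tu)(t)\|_{\cH^\sigma}\le C_\omega\lan t\ran^{C}$ for all $t$, with a deterministic exponent $C$.
\end{enumerate}
\end{thm}

\begin{rem}
The main example is
\[
u_0^\omega=\sum_n\frac{g_{n,0}}{\lan n\ran^{s+3/2}}e_n,\qquad u_1^\omega=\sum_n\frac{g_{n,1}}{\lan n\ran^{s+1/2}}e_n
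\]
with standard Gaussians. For $3<p\le4$ the condition $s>0$ is optimal for these data. Indeed, if $s\le0$ then $\bE\|P_{\le N}u_0^\omega\|_{L^1}\to\infty$. By the zero-one law and Fernique's theorem, $u_0^\omega$ is then almost surely not an integrable function, and the nonlinearity in \eqref{eq:wave} is undefined. The threshold moves from $\frac13$ to $0$ for $p=4$, and from $\frac12$ to $\frac14$ for $p=5$.
\end{rem}

\begin{rem}
Through the summand $\cH^{s'}$, Theorem \ref{thm:main} contains the theorem of \cite{SX} and its quintic counterpart. Below $\frac{p-3}{p-1}$ we do use the pointwise bound on the coefficients, so randomizations of arbitrary elements of $\cH^s$ are not covered. We do not know whether $\nu$ can be lowered when $p>4$.
\end{rem}

The energy method bounds the work done by the rough part of $u$ on its finite energy part as though the two were correlated in the worst possible way. We show that there are too few solutions for this to happen. At the resolution relevant to a frequency $M$, the approximate solutions of energy $\cE$ are described by a deterministic net with about $\exp(\cE M^{1+2\nu})$ elements. For each element we evolve the random data of frequency $M$ linearly, in the potential created by that element. One Fourier mode has energy about $M^{-1-2s}$, so a union bound over the net costs a correction of the data of energy about $\cE M^{2\nu-2s}\ll\cE$. Subtracting these linear waves from $u$ turns a decomposition with energy $\cE$ into one with energy $\cE/4$. We start from the very large energy of a truncated solution and repeat this step.

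Linear evolutions adapted to the solution are due to Bringmann \cite{Br} and were developed by Deng, Nahmod and Yue \cite{DNY}. There the potential is independent of the high frequency data. Here it is not, and counting takes the place of independence. The integration by parts in time comes from \cite{OP1}, and a cutoff frequency growing with the time interval was used in \cite{BT3}. To count solutions we follow them by an observer which receives finitely many corrections, an idea from control theory \cite{LiMi,MP}. A different globalization argument, based on quasi-invariance, has been applied to one-dimensional equations in \cite{FT,Kn}.

\section{Preliminaries}

\subsection{Deterministic preliminaries}
The letters $K,L,M,N,T$ denote dyadic integers. We write $\|\cdot\|_q$ for the norm of $L^q(\bT^3)$, $\lan\cdot,\cdot\ran$ for the real $L^2$ pairing, $\dot w=\ptd_tw$ and $\bw=(w,\dot w)$. Put
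\[
f(w)=|w|^{p-1}w,\qquad\Lambda=(1-\Delta)^{1/2},\qquad\cL=\ptd_t^2+\Lambda^2,
\]
\[
\|\bw\|_{\cH^1}^2=\|\Lambda w\|_2^2+\|\dot w\|_2^2,\qquad E(w)=\tfrac12\|\bw\|_{\cH^1}^2+\tfrac1{p+1}\|w\|_{p+1}^{p+1}.
\]
Then \eqref{eq:wave} reads $\cL u+f(u)=u$. As $p\le5$, both $2(p-2)$ and $\frac32(p-1)$ are at most $p+1$. Hence, if $E(w)\le\cE$ and $\cE\ge1$,
\begin{equation}\label{eq:basic}
\big\||w|^{p-2}\big\|_2^2+\|f(w)\|_1+\|f'(w)\|_{3/2}^{3/2}+\|\nabla_{t,x}f'(w)\|_1\lesssim\cE .
\end{equation}

Fix a smooth, radial, radially nonincreasing function $\varphi$, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. Let $P_{\le L}=\varphi(D/L)$, $P_1=P_{\le1}$, $P_L=P_{\le L}-P_{\le L/2}$ for $L\ge2$, and $\tP_L=P_{L/2}+P_L+P_{2L}$, where $P_{1/2}=0$. Thus $\tP_LP_L=P_L$. Bernstein's inequalities will be used freely.

Suppose that a symbol $m$ is supported in $|\xi|\lesssim L$ and that $|\ptd^\alpha m|\lesssim_\alpha L^{k-|\alpha|}$. Its kernel on $\bR^3$ has $L^1$ norm $O(L^k)$ and first absolute moment $O(L^{k-1})$. So, for $1\le q\le\infty$,
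\begin{equation}\label{eq:comm}
\|m(D)g\|_q\lesssim L^k\|g\|_q,\qquad \|[m(D),W]g\|_1\lesssim L^{k-1}\|\nabla W\|_q\|g\|_{q'} .
\end{equation}
If $g=\tP_{L'}g$ and $L'\ge8L$, then $[P_L,W]g=P_L[W,\tP_{L'}]g$. It follows that for all $L,L'$,
\begin{equation}\label{eq:comm2}
\|[P_L,W]g\|_1\lesssim\max(L,L')^{-1}\|\nabla W\|_q\|g\|_{q'}\qquad\text{if } g=\tP_{L'}g .
\end{equation}

On an interval $I=[t_0,t_1]$ of length at most $T$, let $\cI F(t)=\int_{t_0}^tS(t-t')(0,F(t'))\,dt'$. Solutions are understood in the Duhamel sense. We need the Strichartz estimate \cite{Ka}
\begin{equation}\label{eq:str}
\|\cI F\|_{X(I)}+\|(\cI F,\ptd_t\cI F)\|_{C(I;\cH^1)}\le C_T\|F\|_{L^1(I;L^2)},
\end{equation}
and the finite energy theory.

\begin{prop}[\cite{SS,BG,Tao}]\label{prop:finite}
For $3<p\le5$, data with $\|\bu\|_{\cH^1}\le C_0$ generate a global solution of \eqref{eq:wave} with $\|u\|_{X([0,1])}\le C(C_0)$. The Hamiltonian is conserved, and $\cH^2$ regularity persists.
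\end{prop}

For $p=5$ the references work on $\bR^3$. The periodic statement follows by cutting off the periodic data outside a large cube and using finite speed of propagation.

\subsection{Probabilistic preliminaries}
The first lemma is standard.

\begin{lem}\label{lem:free}
Let $\bv\in\cH^\gamma$ and $\delta>0$. Almost surely, $\bv^\omega\in\cH^\gamma$ and, for all large $M$,
\[
\sup_{|t|\le2M}\Big(\|P_MS(t)\bv^\omega\|_\infty+M^{-1}\|\ptd_tP_MS(t)\bv^\omega\|_\infty\Big)\le M^{-\gamma+\delta}.
\]
\end{lem}

\begin{proof}
We have $\bE\|\bv^\omega\|_{\cH^\gamma}^2<\infty$. By \eqref{eq:subg}, at a fixed $(t,x)$ either function exceeds $\frac14M^{-\gamma+\delta}$ in modulus with probability at most $2\exp(-c'M^{2\delta})$. Apply this on a grid of mesh $M^{-5}$ and use the Borel--Cantelli lemma. By Bernstein's inequality the gradients in $(t,x)$ are $O(M^{\frac52-\gamma}\|\bv^\omega\|_{\cH^\gamma})$, which controls the remaining points.
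\end{proof}

The second lemma says that many linear functionals of a random vector can be made small by one correction, with extremely high probability. For Gaussian vectors a statement of this kind follows from the isoperimetric inequality \cite{Bor}. We use a greedy argument in the manner of \cite{FK}.

\begin{lem}\label{lem:greedy}
Let $a$ be a random vector in a Euclidean space, with $\bE e^{\lan a,\phi\ran}\le e^{\tau|\phi|^2}$ for all $\phi$. Let $\cD=-\cD$ be a finite subset of the unit ball, let $\Theta>0$, and let $\lambda>0$ satisfy $\lambda^2\ge16\tau\log(2\#\cD)$. With probability at least $1-e^{-\Theta}$, there is a vector $\phi$ such that
\[
|\phi|^2\le16\tau\Theta,\qquad|\lan a-\phi,\xi\ran|\le\lambda\quad\text{for all }\xi\in\cD .
\]
\end{lem}

\begin{proof}
Markov's inequality for $\exp(\lan a,\phi\ran/4\tau)$ gives $\bP(\lan a,\phi\ran>\frac14|\phi|^2+4\tau x)\le e^{-x}$. Hence, outside an event of probability at most $e^{-\Theta}$,
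\[
\lan a,\phi\ran\le\tfrac14|\phi|^2+4\tau\big(\Theta+n\log(2\#\cD)\big)
\]
for all $n\ge1$ and all $\phi=\lambda(\xi_1+\dots+\xi_n)$ with $\xi_i\in\cD$. Start from $\phi=0$. As long as $\lan a-\phi,\xi\ran>\lambda$ for some $\xi\in\cD$, replace $\phi$ by $\phi+\lambda\xi$. Each step lowers $|a-\phi|^2$ by at least $\lambda^2$. After $n$ steps,
\[
n\lambda^2\le2\lan a,\phi\ran-|\phi|^2\le-\tfrac12|\phi|^2+8\tau\Theta+\tfrac12n\lambda^2 .
\]
Thus $n\lambda^2+|\phi|^2\le16\tau\Theta$. The procedure therefore stops, at a suitable $\phi$.
\end{proof}

\section{Probabilistic analysis of NLW}

Fix $\bu$ as in Theorem \ref{thm:main}, a number $\sigma\in(\nu,\min(s,s'))$, and $\delta>0$ with
\[
10\delta<\min\Big(\sigma-\nu,\ s-\sigma,\ s'-\sigma,\ s'-\frac{p-3}{p-1}\Big).
\]
Implicit constants may depend on these choices, on $p$ and on the constant in \eqref{eq:subg}. They never depend on $\omega,K,L,M,N,T$. Let $u_N$ be the global solution of the truncated problem
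\begin{equation}\label{eq:trunc}
(\ptd_t^2-\Delta)u_N+f(u_N)=0,\qquad(u_N,\ptd_tu_N)|_{t=0}=P_{\le N}\bu^\omega .
\end{equation}
We shall split $u_N$ into two parts of the following kinds.

\begin{defn}
The class $\cW(\cE,T)$ consists of the real functions $w\in C([0,T];H^2)\cap C^1([0,T];H^1)$ with $\ddot w\in L^\infty([0,T];L^2)$ such that $E(w(t))\le\cE$ on $[0,T]$ and, for some $R,r\in L^\infty([0,T];L^2)$,
\begin{equation}\label{eq:class}
\cL w+f(w)=R+r,\qquad\|R(t)\|_2\le\cE^{1/2},\qquad\|P_Lr(t)\|_1\le\cE/L
\end{equation}
for all $L$ and almost all $t$.

A function $y$ on $[0,T]\times\bT^3$ is flat if it is a finite sum $\sum_{M\ge4}y_M$, where $y_M$ is real, of class $W^{2,\infty}$ in time with values in the range of $P_M$, and
\begin{equation}\label{eq:flat}
\|y_M(t)\|_\infty+M^{-1}\|\dot y_M(t)\|_\infty+\sup_{0\le t'\le1}\|S(t')\by_M(t)\|_\infty\le M^{-\sigma}\qquad(0\le t\le T).
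\end{equation}
\end{defn}

The aim of this section is the following bound, which is uniform in $N$.

\begin{prop}\label{prop:apriori}
Almost surely there is $K_0(\omega)$ with the following property. For all $N$ and $T$, and all $K\ge\max(K_0,T^{1/\delta})$, one can write $u_N=y+w$ on $[0,T]$ with $y$ flat and $w\in\cW(K^2,T)$.
\end{prop}

From now on $K$ exceeds a large deterministic constant, and
\begin{equation}\label{eq:param}
T\le K^\delta,\qquad\cE=K^2,\qquad M\ge K .
\end{equation}
The symbol $\lessapprox$ means $\lesssim$ up to a fixed power of $\log M$. To the frequency $M$ we attach an amplitude $A$ and a resolution $d_L$ at each frequency $L$:
\[
A=M^{1-\nu},\qquad d_L=\begin{cases}M^{-\nu}(L/M)^{1/2},&L\le M,\\ M^{-\nu}(L/M)^2,&L\ge M.\end{cases}
\]
For a pair $\bze=(\zeta_0,\zeta_1)$ we set
\[
\|\bze\|_*=\sup_L\ d_L^{-1}\max\big(\|P_L\zeta_0\|_\infty,\ L^{-1}\|P_L\zeta_1\|_\infty\big).
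\]
Let $f_A$ be the odd function with $f_A'=\min(f',f'(A))$. Note that $M^2\le f'(A)\le pM^3$, and that
\begin{equation}\label{eq:tail}
\|f(w)-f_A(w)\|_1\le A^{-1}\|w\|_{p+1}^{p+1}.
\end{equation}
We need two deterministic results, both proved in Section \ref{sec:det}.

\begin{prop}[Entropy bound]\label{prop:entropy}
There is a finite set $\cN=\cN(T,K,M)\subset\cW(\cE,T)$ with
\[
\log\#\cN\lessapprox T\cE M^{1+2\nu}
\]
such that every $w\in\cW(\cE,T)$ satisfies $\sup_{0\le t\le T}\|\bw(t)-\bar\bw(t)\|_*\le4$ for some $\bar w\in\cN$.
\end{prop}

\begin{lem}[Linearization]\label{lem:lin}
Let $w,\zeta$ be real functions on $\bT^3$ with $\|w\|_{H^1}^2+\|w\|_{p+1}^{p+1}+\|\zeta\|_{H^1}^2\lesssim\cE$ and
\begin{equation}\label{eq:close}
\sum_{L\le M}\|P_L\zeta\|_\infty\lesssim1,\qquad\|P_L\zeta\|_\infty\lesssim d_L\quad(L>M).
\end{equation}
Then, for every $L$ and every $\mu\gtrsim L^2$,
\[
\big\|P_L\big(f_A(w+\zeta)-f_A(w)\big)-\min(f_A'(w),\mu)P_L\zeta\big\|_1\lessapprox\frac{\cE}{\min(L,A)} .
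\]
\end{lem}

We fix the sets $\cN$, and a decomposition \eqref{eq:class} for each of their elements. These objects do not depend on $\omega$. Up to boundary terms, the work exchanged between $y$ and $w$ is
\[
J_t(w,y)=\int_0^t\big(\lan\cL y,\dot w\ran-\lan f(w),\dot y\ran\big)\,dt' .
\]
The next lemma attaches to each element of $\cN$ a random wave which does little work on it.

\begin{lem}\label{lem:adapt}
Almost surely the following holds once $K$ is large enough. Let $T,M$ satisfy \eqref{eq:param}, let $N$ be arbitrary, let $\bar w\in\cN(T,K,M)$, and put $V=\min(f'(\bar w),M^2)$. There is a function $y_M$ as in \eqref{eq:flat}, equal to zero if $M\ge4N$, such that on $[0,T]$:
\begin{enumerate}[(i)]
\item $\|\by_M(0)-P_MP_{\le N}\bu^\omega\|_{\cH^1}\lesssim M^{-\delta}\cE^{1/2}$;
\item $\cL y_M+Vy_M=R_M+r_M$, with $\|R_M\|_2\lesssim M^{-3\delta}\cE^{1/2}$ and $\|r_M\|_1\lesssim M^{-1-3\delta}\cE$;
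\item $|J_t(\bar w,y_M)|\lesssim M^{-\delta}\cE$.
\end{enumerate}
\end{lem}

\begin{proof}
If $M\ge4N$ then $P_MP_{\le N}=0$, and $y_M=0$ works. Otherwise write $\bu=\bu^\flat+\bu^\sharp$ with $\bu^\flat\in\cF^s$ and $\bu^\sharp\in\cH^{s'}$. We construct $y_M=y^\flat+y^\sharp$ accordingly. From \eqref{eq:basic} and $V\le M^2$ we get
\begin{equation}\label{eq:V}
\|V\|_1+\|\nabla_{t,x}V\|_1\lesssim\cE,\qquad\|V\|_2\lesssim M^{\frac{p-3}{p-1}}\cE^{1/2}\le(M\cE)^{1/2}.
\end{equation}

\emph{Step 1: the part in $\cH^{s'}$.} Here the free wave $y^\sharp=P_MP_{\le N}S(t)\bu^{\sharp,\omega}$ suffices, as in \cite{SX}. By Lemma \ref{lem:free}, it contributes $O(M^{-s'+\delta})$ to the left side of \eqref{eq:flat}. We take
\[
R_M=\cL y^\sharp+Vy^\sharp=(1+V)y^\sharp,
\]
which satisfies (ii) by \eqref{eq:V}. Let $f_1$ be odd with $f_1'=\min(f',M^2)$. The difference $f-f_1$ vanishes unless its argument has modulus $\gtrsim M^{2/(p-1)}$. Therefore
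\[
\|\tP_Mf(\bar w)\|_1\lesssim M^{-1}\|V\nabla\bar w\|_1+\|(f-f_1)(\bar w)\|_1\lesssim M^{-\frac2{p-1}}\cE .
\]
It follows that $|J_t(\bar w,y^\sharp)|\lesssim T\cE M^{\frac{p-3}{p-1}-s'+\delta}\le M^{-\delta}\cE$.

\emph{Step 2: a unitary evolution.} Let $\cK$ be the space of complex trigonometric polynomials with spectrum in $M/4\le|n|\le4M$, viewed as a real subspace of $L^2$. Put
\[
B=(2\Lambda)^{-1/2}\tP_M,\qquad H(t)=\Lambda+BV(t)B .
\]
The operator $H(t)$ is self-adjoint on $\cK$, has norm $O(M)$, and is Lipschitz in $t$. For $\beta\in\cK$ define
\[
i\dot b=Hb,\qquad b(0)=\beta,\qquad y^\flat=\re\Lambda^{-1}P_Mb .
\]
Then $\|b(t)\|_2=\|\beta\|_2$ and $\dot y^\flat=\im\Lambda^{-1}P_MHb$. Consequently
\begin{equation}\label{eq:yb}
\|\by^\flat\|_{\cH^1}\lesssim\|\beta\|_2,\qquad M\|y^\flat\|_\infty+\|\dot y^\flat\|_\infty\lesssim\|b\|_\infty .
\end{equation}
Differentiating once more gives
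\begin{equation}\label{eq:Ly}
\cL y^\flat=-\re\Lambda^{-1}P_M\big(\Lambda BVB+BVB\Lambda+BVB^2VB+iB\dot VB\big)b .
\end{equation}
In the first two terms we commute $V$ to the left. Since $2P_MB^2=\Lambda^{-1}P_M$, they give $-Vy^\flat$, with an error $O(M^{-2}\|\nabla V\|_1\|b\|_\infty)$ in $L^1$ by \eqref{eq:comm}. The last two terms have $L^1$ norms $O(M^{-3}\|V\|_2^2\|b\|_\infty)$ and $O(M^{-2}\|\dot V\|_1\|b\|_\infty)$. By \eqref{eq:V},
\begin{equation}\label{eq:err}
\|\cL y^\flat+Vy^\flat\|_1\lesssim M^{-2}\cE\|b\|_\infty .
\end{equation}

\emph{Step 3: the choice of $\beta$.} Let $\bar R,\bar r$ be the terms of \eqref{eq:class} for $\bar w$. For $t\in[0,T]$, $t'\in[0,1]$ and $x\in\bT^3$, consider the following real linear functionals of $\beta$:
\begin{equation}\label{eq:func}
\begin{gathered}
M^{-3/2}\re b(t,x),\qquad M^{-3/2}\im b(t,x),\qquad M^{-1/2}\big(S(t')\by^\flat(t)\big)(x),\\
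\cE^{-1/2}\lan\by^\flat(t),\bar\bw(t)\ran_{\cH^1},\qquad T^{-1}\cE^{-1/2}\int_0^t\lan\bar R,\dot y^\flat\ran .
\end{gathered}
\end{equation}
They are deterministic, and their norms are $O(1)$ by \eqref{eq:yb}. They are also Lipschitz in $(t,t',x)$, in the dual norm, with constant $O(M^3)$. To see this, use $\cE\le M^2$, the bound $\|\cL y^\flat\|_2\lesssim M^3\|\beta\|_2$ given by \eqref{eq:Ly}, the bound $\|\tP_M\cL\bar w\|_2\lesssim M^{3/2}\cE$ given by \eqref{eq:class}, and the identity
\begin{equation}\label{eq:cross}
\frac d{dt}\lan\by^\flat,\bar\bw\ran_{\cH^1}=\lan\cL y^\flat,\dot{\bar w}\ran+\lan\cL\bar w,\dot y^\flat\ran .
\end{equation}
Let $\cD$ consist of the functionals \eqref{eq:func} with parameters in a grid of mesh $M^{-5}$, divided by a fixed constant, together with an orthonormal basis of $\cK$ and the negatives of all these vectors. Then $\#\cD\le M^C$.

Since $\bu^\flat\in\cF^s$, the random vector
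\[
a=\tP_MP_{\le N}\big(\Lambda u_0^{\flat,\omega}+iu_1^{\flat,\omega}\big)\in\cK
\]
satisfies the hypothesis of Lemma \ref{lem:greedy} with $\tau=CM^{-1-2s}$. We apply that lemma with
\[
\lambda=M^{-\frac12-s+\delta},\qquad\Theta=\log\#\cN+M .
\]
For a given $M$ there are $O(\log^2M)$ pairs $(T,K)$ and $O(1)$ distinct operators $\tP_MP_{\le N}$. The probability of failure for some $T,K,N,\bar w$ is therefore $O(e^{-M}\log^2M)$. Almost surely there is no failure for large $M$. We take $\beta=a-\phi$, where $\phi$ is given by the lemma. By Proposition \ref{prop:entropy},
\begin{equation}\label{eq:phi}
\|\phi\|_2^2\lessapprox T\cE M^{2\nu-2s}.
\end{equation}
The basis vectors in $\cD$ give $\|\beta\|_2\lesssim M^{3/2}\lambda$. By the Lipschitz bound, all the quantities \eqref{eq:func} are then $O(\lambda)$, on or off the grid.

\emph{Step 4: conclusion.} We now have $\|b\|_\infty\lesssim M^{1-s+\delta}$, and $y^\flat$ contributes $O(M^{-s+\delta})$ to the left side of \eqref{eq:flat}. So \eqref{eq:flat} holds for large $K$. Statement (ii) follows from \eqref{eq:err}, with $r_M=\cL y^\flat+Vy^\flat$. At time zero,
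\[
\by^\flat(0)=\big(\Lambda^{-1}P_M\re\beta,\ P_M\im\beta+\Lambda^{-1}P_MBVB\im\beta\big).
\]
The term containing $V$ has $L^2$ norm $\lesssim M^{-2}\|V\|_2\|\beta\|_\infty\lesssim M^{-1/2}\cE^{1/2}$. Together with \eqref{eq:phi} this gives (i). Finally, \eqref{eq:class} and \eqref{eq:cross} show that
\[
J_t(\bar w,y^\flat)=\Big[\lan\by^\flat,\bar\bw\ran_{\cH^1}\Big]_0^t-\int_0^t\lan\bar R,\dot y^\flat\ran-\int_0^t\lan\tP_M\bar r,\dot y^\flat\ran .
\]
The right side is $O(T\cE^{1/2}\lambda+T\cE M^{-s+\delta})$, which proves (iii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:apriori}]
Fix $\omega$ such that Lemma \ref{lem:adapt} holds, $\bu^\omega\in\cH^\sigma$ and $u_0^\omega\in L^\infty$. The last two conditions hold almost surely by Lemma \ref{lem:free}. Fix $N$ and $T$, and write $u=u_N$. If $K$ is very large, depending on $N$ and $\omega$, conservation of the Hamiltonian allows us to take $y=0$, $w=R=u$ and $r=0$. It is thus enough to pass from a decomposition at level $K$ to one at level $K/2$, whenever $K\ge\max(K_0,T^{1/\delta})$.

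Suppose that $u=y^0+w^0$, with $y^0$ flat and $w^0\in\cW(\cE,T)$. For each $M\ge K$, choose $\bar w_M\in\cN(T,K,M)$ close to $w^0$ as in Proposition \ref{prop:entropy}. Let $y_M$ be the corresponding function from Lemma \ref{lem:adapt}, and define
\[
y=\sum_{M\ge K}y_M,\qquad w=u-y .
\]
Then $y$ is flat and $\|y\|_\infty\lesssim K^{-\sigma}$. We must show that $w\in\cW(\cE/4,T)$.

By Lemma \ref{lem:adapt}(i),
\[
\|\bw(0)\|_{\cH^1}\lesssim K^{1-\sigma}\|\bu^\omega\|_{\cH^\sigma}+K^{-\delta}\cE^{1/2},\qquad\|w(0)\|_\infty\lesssim1+\|u_0^\omega\|_\infty .
\]
So $E(w(0))\le K^{-\delta}\cE$ if $K_0$ is large. Let $[0,t_*]$ be the largest initial subinterval of $[0,T]$ on which $E(w)\le\cE$. We work on this interval. The equation for $w$ is
\begin{equation}\label{eq:w}
\cL w+f(w)=G-\sum_{M\ge K}\big(\cL y_M+f'(w)y_M\big),
\end{equation}
where $G=u-\big(f(w+y)-f(w)-f'(w)y\big)$. By Taylor's formula and \eqref{eq:basic},
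\begin{equation}\label{eq:G}
\|G\|_2\lesssim\cE^{1/4}+K^{-2\sigma}\cE^{1/2}\lesssim K^{-3\delta}\cE^{1/2}.
\end{equation}
When $M$ is fixed we write $\bar w=\bar w_M$, $\Gamma=\min(f',M^2)$, $V=\Gamma(\bar w)$ and
\[
\zeta=w-\bar w=(w^0-\bar w)+(y^0-y).
\]
The two expressions for $\zeta$ give, respectively,
\begin{equation}\label{eq:zeta}
\|\bze\|_{\cH^1}\lesssim\cE^{1/2},\qquad\|P_L\zeta\|_\infty+L^{-1}\|P_L\dot\zeta\|_\infty\lesssim d_L+L^{-\sigma}.
\end{equation}
Since $\sigma>\nu$, the function $\zeta$ satisfies \eqref{eq:close}.

\emph{Step 1: the error terms.} We split
\[
f'(w)-V=\big(f'(w)-\Gamma(w)\big)+\big(\Gamma(w)-\Gamma(\bar w+P_{\le M}\zeta)\big)+\big(\Gamma(\bar w+P_{\le M}\zeta)-\Gamma(\bar w)\big).
\]
We have $0\le f'-\Gamma\le M^{-1}(f')^{3/2}$, $\|\zeta-P_{\le M}\zeta\|_2\lesssim\cE^{1/2}/M$ and $\|P_{\le M}\zeta\|_\infty\lesssim1$. By \eqref{eq:basic}, the first two brackets are $O(\cE/M)$ in $L^1$ and the third is $O(\cE^{1/2})$ in $L^2$. Next,
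\[
\cL y_M+f'(w)y_M=\tP_M\big(R_M+r_M+(f'(w)-V)y_M\big)+[f'(w),\tP_M]y_M .
\]
The commutator is $O(M^{-1-\sigma}\cE)$ in $L^1$. For $L\ge8M$ its image under $P_L$ equals $[P_L,f'(w)]y_M$, which is $O(L^{-1}M^{-\sigma}\cE)$ in $L^1$. We sum over $M$, using \eqref{eq:G} and Lemma \ref{lem:adapt}(ii), and obtain
\begin{equation}\label{eq:newclass}
\cL w+f(w)=R+r,\qquad\|R\|_2\lesssim K^{-3\delta}\cE^{1/2},\qquad\|P_Lr\|_1\lesssim K^{-3\delta}\cE/L .
\end{equation}

\emph{Step 2: the energy.} Pair \eqref{eq:w} with $\dot w$, and integrate $f'(w)\dot w=\ptd_tf(w)$ by parts in time. This gives
\begin{equation}\label{eq:energy}
\Big[E(w)+\lan f(w),y\ran\Big]_0^t=\int_0^t\lan G,\dot w\ran-\sum_{M\ge K}J_t(w,y_M).
\end{equation}
We compare $J_t(w,y_M)$ with $J_t(\bar w,y_M)$. Put $\eta=\tP_M\zeta$. Apply Lemma \ref{lem:lin} to $\bar w$ and $\zeta$, with $L=M/2,M,2M$ and $\mu=M^2$. In view of \eqref{eq:tail},
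\[
\tP_M\big(f(w)-f(\bar w)\big)=V\eta+\rho,\qquad\|\rho\|_1\lessapprox M^{\nu-1}\cE .
\]
Using Lemma \ref{lem:adapt}(ii), we find
\begin{align*}
J_t(w,y_M)-J_t(\bar w,y_M)&=\int_0^t\big(\lan\cL y_M,\dot\eta\ran-\lan V\eta+\rho,\dot y_M\ran\big)\\
&=-\Big[\lan Vy_M,\eta\ran\Big]_0^t+\int_0^t\big(\lan\dot Vy_M,\eta\ran+\lan R_M+r_M,\dot\eta\ran-\lan\rho,\dot y_M\ran\big).
\end{align*}
By \eqref{eq:zeta}, $\|\eta\|_\infty\lesssim1$, $\|\dot\eta\|_\infty\lesssim M$ and $\|\dot\eta\|_2\lesssim\cE^{1/2}$. With \eqref{eq:flat} and \eqref{eq:V}, the last line is therefore
\[
\lessapprox T\cE\big(M^{-\sigma}+M^{-3\delta}+M^{\nu-\sigma}\big)\lesssim M^{-2\delta}\cE
\]
in modulus. Lemma \ref{lem:adapt}(iii) now yields $|J_t(w,y_M)|\lesssim M^{-\delta}\cE$. We insert this in \eqref{eq:energy}, together with \eqref{eq:G} and $|\lan f(w),y\ran|\lesssim K^{-\sigma}\cE$, and conclude that
\[
E(w(t))\lesssim K^{-\delta}\cE\qquad(0\le t\le t_*).
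\]
If $K_0$ is large, then $E(w)\le\cE/4$ on $[0,t_*]$, so $t_*=T$. By \eqref{eq:newclass}, $w\in\cW(\cE/4,T)$.
\end{proof}

\section{Deterministic analysis of NLW}\label{sec:det}

We keep the conventions \eqref{eq:param}. Put $\bar p=\max(p,4)$ and $\eps=M^{-2-\nu}$, so that $d_L=\eps L^2$ for $L\ge M$. The exponent $\nu$ was chosen to make
\begin{equation}\label{eq:num}
\eps=A^{2-\bar p}.
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:lin}]
For $L>M$ we have $\|P_L\zeta\|_2\lesssim\cE^{1/2}/L$ and $\|P_L\zeta\|_\infty\lesssim\eps L^2$. For $L\ge M^3$, Bernstein's inequality and $\cE\le M^2$ improve the second bound by a factor $(M^3/L)^{3/2}$. Interpolating and summing, we get
\begin{equation}\label{eq:interp}
\sum_{L>M}\|P_L\zeta\|_3\lessapprox(\eps\cE)^{1/3},\qquad\sum_{L>M}L^{-1}\|P_L\zeta\|_6\lessapprox\eps^{2/3}\cE^{1/6}.
\end{equation}
Let $\zeta^+=\zeta-P_{\le M}\zeta$ and $U=\min(A,|w|+|\zeta|)$. Since $|\zeta|\lesssim1+|\zeta^+|$, \eqref{eq:num} and \eqref{eq:interp} give
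\[
\int U^{p+1}\lesssim\cE+A^{p-2}\|\zeta^+\|_3^3\lessapprox\cE .
\]
Moreover $U^{3(p-2)}\le1+A^{2\bar p-7}U^{p+1}$ and $A^{2\bar p-7}=\eps^{-2}A^{-3}$. Hence
\begin{equation}\label{eq:U}
\|U^{p-2}\|_2\lessapprox\cE^{1/2},\qquad\|U^{p-2}\|_3\lessapprox\cE^{1/3}\eps^{-2/3}A^{-1}.
\end{equation}
Write $f_A(w+\zeta)-f_A(w)=W\zeta$, where $W=\int_0^1f_A'(w+\alpha\zeta)\,d\alpha$. The function to be estimated is
\[
[P_L,W]\zeta+\big(W-f_A'(w)\big)P_L\zeta+\big(f_A'(w)-\mu\big)_+P_L\zeta=:\mathrm{I}+\mathrm{II}+\mathrm{III}.
\]

As $|\nabla W|\lesssim U^{p-2}(|\nabla w|+|\nabla\zeta|)$, we have
\begin{equation}\label{eq:W}
\|\nabla W\|_1\lessapprox\cE,\qquad\|\nabla W\|_{6/5}\lessapprox\cE^{5/6}\eps^{-2/3}A^{-1}.
\end{equation}
Thus \eqref{eq:comm2} and \eqref{eq:interp} imply
\[
\|\mathrm{I}\|_1\lesssim L^{-1}\|\nabla W\|_1\sum_{L'\le M}\|P_{L'}\zeta\|_\infty+\|\nabla W\|_{6/5}\sum_{L'>M}\frac{\|P_{L'}\zeta\|_6}{L'}\lessapprox\frac\cE L+\frac\cE A .
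\]

Next, $|\mathrm{II}|\lesssim U^{p-2}(1+|\zeta^+|)|P_L\zeta|$. The part without $\zeta^+$ has integral at most $\|U^{p-2}\|_2\|P_L\zeta\|_2\lessapprox\cE/L$. The integral of the other part is bounded by
\begin{align*}
\|U^{p-2}\|_2\|\zeta^+\|_2\|P_L\zeta\|_\infty&\lessapprox\cE/L\qquad\text{if }L\le M,\\
\|U^{p-2}\|_3\|\zeta^+\|_3\|P_L\zeta\|_3&\lessapprox\cE/A\qquad\text{if }L>M .
\end{align*}

Finally, $(f_A'(w)-\mu)_+\lesssim\min(L^{-1}U^{3(p-1)/2},L^{-2}U^{2(p-1)})$. For $L\le M$ the first bound gives $\|\mathrm{III}\|_1\lessapprox\cE/L$. For $L>M$ the second gives $\|\mathrm{III}\|_1\lesssim\eps A^{p-3}\int U^{p+1}\lessapprox\cE/A$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:entropy}]
Given $w\in\cW(\cE,T)$, we follow $\bw$ by a curve $\bv$ which solves a fixed ordinary differential equation, apart from corrections drawn from a fixed finite list. A weighted energy of $\bw-\bv$ will bound the number of corrections.

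\emph{Step 1: the weighted energy.} Put
\[
\theta=M^{-1-2\nu},\qquad L_0=M^{10},\qquad m_L=\min\big(1,(M/L)^{3/2}\big).
\]
One checks from the definitions that
\begin{equation}\label{eq:weights}
m_L^2d_L^2=\theta L,\qquad m_L^2Ld_L\le\min(L,A).
\end{equation}
Let $m$ be the positive Fourier multiplier with $m^2=\sum_Lm_L^2P_L^2$. On the support of $P_L$, the symbols of $(m/m_L)^{\pm2}$ are of order zero, uniformly in $L$ and $M$. Let $\Pi$ be the orthogonal projection onto $|n|\le2L_0$, and let $\cP$ be the space of real pairs with spectrum in this ball. For a small constant $\kappa>0$, fixed in Step 2, set
\[
V_L=\min\big(f_A'(w),\kappa L^2\big),\qquad Q_t(\bze)=\|m\bze\|_{\cH^1}^2+\sum_{L\le L_0}m_L^2\int V_L(t)(P_L\zeta_0)^2 .
\]
Then $Q_t(\bze)\sim\|m\bze\|_{\cH^1}^2$. We also write $Q_t$ for the associated bilinear form.

\emph{Step 2: two operations which decrease $Q_t$.} For $\bv\in\cP$ and $\alpha\ge0$, let $\bv_\alpha=\exp(-\alpha m^{-2})\bv$. Define $\pi(\bv)=\bv_\alpha$, with the least $\alpha$ for which $\|\bv_\alpha\|_{\cH^1}\le3\cE^{1/2}$. Before that value is reached we have $\|\bv_\alpha\|_{\cH^1}\ge2\|\bw\|_{\cH^1}$, and so
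\[
\frac12\frac d{d\alpha}Q_t(\bw-\bv_\alpha)\le\lan\bw-\bv_\alpha,\bv_\alpha\ran_{\cH^1}+C\kappa\|\bw-\bv_\alpha\|_{\cH^1}\|\bv_\alpha\|_{\cH^1}\le0
\]
if $\kappa$ is small. Therefore
\begin{equation}\label{eq:retract}
Q_t(\bw-\pi(\bv))\le Q_t(\bw-\bv).
\end{equation}

For the second operation, consider the functionals
\[
\ell(\bze)=\pm d_L^{-1}P_L\zeta_0(x),\qquad\ell(\bze)=\pm(Ld_L)^{-1}P_L\zeta_1(x),
\]
where $L\le L_0$ and $x$ lies in a fixed grid of mesh $M^{-11}$. There are at most $M^C$ of them. Define $\psi_\ell\in\cP$ by $\ell(\bze)=\lan m\bze,m\psi_\ell\ran_{\cH^1}$. By \eqref{eq:weights},
\[
Q_t(\psi_\ell)\lesssim L(m_Ld_L)^{-2}=\theta^{-1}.
\]
The first component of $\psi_\ell$ is either zero or $\pm d_L^{-1}(m\Lambda)^{-2}P_L$ applied to the Dirac mass at $x$. It has frequency $\sim L$ and $L^1$ norm $\lesssim(d_Lm_L^2L^2)^{-1}$. Hence
\[
|Q_t(\bze,\psi_\ell)-\ell(\bze)|\le C\kappa\|\bze\|_* .
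\]
Now let $\bze=\bw-\bv$ with $\|\bv\|_{\cH^1}\le4\cE^{1/2}$. By Bernstein's inequality, the frequencies $L>L_0$ contribute less than $1$ to $\|\bze\|_*$. If $\|\bze\|_*>1$, the supremum is thus attained at some $L\le L_0$. Since the grid is much finer than $1/L_0$, there is an $\ell$ with $\ell(\bze)\ge\frac12\|\bze\|_*$. For small $\kappa$ we get $Q_t(\bze,\psi_\ell)\ge\frac14$. Expanding the square and using \eqref{eq:retract}, we obtain for a small constant $c_0>0$
\begin{equation}\label{eq:kick}
Q_t\big(\bw-\pi(\bv+c_0\theta\psi_\ell)\big)\le Q_t(\bw-\bv)-\tfrac14c_0\theta .
\end{equation}
We call the map $\bv\mapsto\pi(\bv+c_0\theta\psi_\ell)$ a correction. This map depends on $\ell$ but not on $w$.

\emph{Step 3: the curve $\bv$.} Let $h=M^{-20}$ and start from $\bv=0$. At each time $kh\in[0,T)$, apply corrections satisfying \eqref{eq:kick} until $\|\bw-\bv\|_*\le1$. This takes finitely many steps because $Q_t\ge0$. Then let $\bv=(v,\dot v)\in\cP$ evolve until time $(k+1)h$ by
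\[
\cL v+\Pi f_A(v)=0 .
\]
Put $\zeta=w-v$. Each interval starts with $\|\bv\|_{\cH^1}\le3\cE^{1/2}$. Since $f_A'\le pM^3$, we have $\|\ptd_t\bv\|_{\cH^1}\lesssim L_0\|\bv\|_{\cH^1}$. By \eqref{eq:class}, $\|\ptd_t\Pi\bw\|_{\cH^1}\lesssim L_0^{3/2}\cE\le M^{17}$. Also $\|\cdot\|_*\lesssim\theta^{-1/2}\|\cdot\|_{\cH^1}$, with $\theta^{-1/2}\le M$. By the choice of $h$, and the bound for $L>L_0$ in Step 2, it follows that
\begin{equation}\label{eq:track}
\|\bv\|_{\cH^1}\le4\cE^{1/2},\qquad\|\bze\|_*\le2
\end{equation}
throughout each interval. In particular $w$ and $-\zeta$ satisfy the hypotheses of Lemma \ref{lem:lin}.

\emph{Step 4: growth between corrections.} We claim that inside each interval, almost everywhere,
\begin{equation}\label{eq:growth}
\frac d{dt}Q_t(\bze(t))\lessapprox\cE .
\end{equation}
We have $\cL\zeta=R+r-f(w)+\Pi f_A(v)$. Write $\zeta_L=P_L\zeta$. For $L>L_0$, Bernstein's inequality gives $\|\cL\zeta_L\|_2\lesssim L^{3/2}\cE$. These frequencies contribute at most $C\sum_{L>L_0}m_L^2L^{3/2}\cE^{3/2}\lesssim1$.

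There are $O(\log M)$ frequencies $L\le L_0$. For each of them $P_L\Pi=P_L$, and the contribution is
\begin{equation}\label{eq:contrib}
2m_L^2\lan\cL\zeta_L+V_L\zeta_L,\dot\zeta_L\ran+m_L^2\int\dot V_L\zeta_L^2 .
\end{equation}
By Lemma \ref{lem:lin}, \eqref{eq:class} and \eqref{eq:tail},
\[
\|\cL\zeta_L+V_L\zeta_L-P_LR\|_1\lessapprox\cE/\min(L,A).
\]
On the other hand, $m_L^2\|\dot\zeta_L\|_\infty\le2\min(L,A)$ by \eqref{eq:weights} and \eqref{eq:track}, and $|\lan P_LR,\dot\zeta_L\ran|\lesssim\cE$. So the first term of \eqref{eq:contrib} is $\lessapprox\cE$.

For the second term, note that $|\dot V_L|\lesssim U^{p-2}|\dot w|$, with $U$ as in the proof of Lemma \ref{lem:lin}. By \eqref{eq:U}, $\dot V_L$ obeys the same bounds \eqref{eq:W} as $\nabla W$. If $L\le M$, the term is $\lesssim\|\dot V_L\|_1\lessapprox\cE$. If $L>M$, then \eqref{eq:interp} and \eqref{eq:weights} bound it by
\[
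2m_L^2d_L\|\dot V_L\|_{6/5}\|\zeta_L\|_6\lessapprox\frac AL\cdot\frac{\cE^{5/6}}{\eps^{2/3}A}\cdot L\eps^{2/3}\cE^{1/6}=\cE .
\]
This proves \eqref{eq:growth}.

\emph{Step 5: counting.} Initially $Q_0(\bw(0))\lesssim\cE$. By \eqref{eq:kick} and \eqref{eq:growth}, the total number of corrections is $\lessapprox T\cE/\theta$. Record in order the pairs $(k,\ell)$ describing them. Each pair takes at most $M^C$ values, so the logarithm of the number of possible records is $\lessapprox T\cE/\theta=T\cE M^{1+2\nu}$. The record alone determines the curve $\bv$. By \eqref{eq:track}, two elements of $\cW(\cE,T)$ with the same record stay within distance $4$ in the norm $\|\cdot\|_*$. We form $\cN$ by choosing one element for each record that occurs.
\end{proof}

The last deterministic ingredient is the usual stability lemma.

\begin{lem}\label{lem:stab}
Let $I$ have length at most $T$. Suppose that $u,\tilde u,z,\tilde z\in X(I)$ satisfy
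\[
u=z-\cI f(u),\qquad\tilde u=\tilde z-\cI f(\tilde u),\qquad\|\tilde u\|_{X(I)}\le C_0 .
\]
There is $C_1=C_1(C_0,T)$ such that, if $\|z-\tilde z\|_{X(I)}\le1/C_1$, then
\[
\|u-\tilde u\|_{X(I)}+\|f(u)-f(\tilde u)\|_{L^1(I;L^2)}\le C_1\|z-\tilde z\|_{X(I)} .
\]
\end{lem}

\begin{proof}
Since $\frac{2p}{p-3}\ge p$, on any subinterval $I'$ we have
\begin{equation}\label{eq:holder}
\|f(u)-f(\tilde u)\|_{L^1(I';L^2)}\le C_T\big(\|\tilde u\|_{X(I')}+\|u-\tilde u\|_{X(I')}\big)^{p-1}\|u-\tilde u\|_{X(I')} .
\end{equation}
Split $I$ into consecutive intervals $I_1,\dots,I_k$, with $k\le C(C_0,\gamma)$, on which $\|\tilde u\|_{X(I_j)}\le\gamma$. Let $x_j=\|u-\tilde u\|_{X(I_j)}$. By \eqref{eq:str},
\[
x_j\le\|z-\tilde z\|_{X(I)}+C_T\sum_{i\le j}(\gamma+x_i)^{p-1}x_i ,
\]
and the same holds with $I_j$ replaced by an initial segment of it. Choose $\gamma$ with $C_T(2\gamma)^{p-1}\le\frac12$. If $2^k\|z-\tilde z\|_{X(I)}<\gamma$, continuity and induction give $x_j\le2^j\|z-\tilde z\|_{X(I)}$. We conclude by \eqref{eq:holder}.
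\end{proof}

\section{Almost sure global well-posedness}

We first turn Proposition \ref{prop:apriori} into a space-time bound.

\begin{prop}\label{prop:X}
Almost surely, the solutions of \eqref{eq:trunc} satisfy $\sup_N\|u_N\|_{X([0,T])}<\infty$ for every $T$.
\end{prop}

\begin{proof}
Take $u_N=y+w$ from Proposition \ref{prop:apriori}, with $K$ independent of $N$. Given $t_0\in[0,T]$, let $\tilde u$ solve \eqref{eq:wave} with data $\bw(t_0)$ at time $t_0$. Proposition \ref{prop:finite} gives $\|\tilde u\|_{X([t_0,t_0+1])}\le C(K)$. The free evolutions from time $t_0$ of the data of $u_N$ and $\tilde u$ differ by $S(t-t_0)\by(t_0)$. By \eqref{eq:flat}, for $h\le1$,
\[
\|S(t-t_0)\by(t_0)\|_{X([t_0,t_0+h])}\lesssim h^{\frac{p-3}{2p}} .
\]
For some $h>0$ depending only on $K$, Lemma \ref{lem:stab} thus gives $\|u_N\|_{X([t_0,t_0+h])}\le C(K)+1$. We cover $[0,T]$ by such intervals.
\end{proof}

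\begin{proof}[Proof of Theorem \ref{thm:main}]
The hypotheses are unchanged when $u_1$ is replaced by $-u_1$, so we only treat $t\ge0$. Let $z=S(t)\bu^\omega$ and $z_N=P_{\le N}z$. Apply Lemma \ref{lem:free} with $\gamma=\sigma$. Almost surely, for every $T$, we have $z_N\to z$ uniformly on $[0,T]\times\bT^3$, and $(z_N,\dot z_N)\to(z,\dot z)$ in $C([0,T];\cH^\sigma)$.

By Proposition \ref{prop:X} and Lemma \ref{lem:stab}, $(u_N)$ is a Cauchy sequence in $X([0,T])$, and $(f(u_N))$ is a Cauchy sequence in $L^1([0,T];L^2)$. The limit $u$ satisfies $u=z-\cI f(u)$. By \eqref{eq:str}, the pairs $(u_N-z_N,\dot u_N-\dot z_N)$ converge in $C([0,T];\cH^1)$. This proves existence and the convergence in (i). Uniqueness is Lemma \ref{lem:stab} with $z=\tilde z$.

If $\sigma_1<\sigma$, every flat function satisfies $\|\by(t)\|_{\cH^{\sigma_1}}\le C(\sigma,\sigma_1)$. We use Proposition \ref{prop:apriori} with the least admissible $K$ and let $N\to\infty$, to obtain
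\[
\sup_{0\le t\le T}\|(u,\ptd_tu)(t)\|_{\cH^{\sigma_1}}\le C\big(K_0(\omega)+T^{1/\delta}\big).
\]
Finally we let $\sigma$ increase to $\min(s,s')$ along a sequence and intersect the corresponding events. This gives (i) and (ii) in the stated range.
\end{proof}

\end{document}
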